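\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{\Large\textbf{On semistable models of the Lubin--Tate spaces\\ of level two and resolution of singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

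\begin{abstract}
The stable reduction of a Lubin--Tate curve in odd residue characteristic is known to be built from a short list of supersingular curves. We prove that no such description exists in general height. Up to a rational factor, every variety over $\overline{\FF}_p$ is birational to a stratum of every semistable model of a suitable Lubin--Tate space of level between $\pi$ and $\pi^2$. If all these spaces have semistable models, or merely regular models with normal crossings, then every projective variety over $\overline{\FF}_p$ has a resolution of singularities. In equal characteristic, the existence of such regular models is equivalent to resolution. For the principal level, we show that every semistable model of $\cX(\pi^2)$ in height at least $3$ has a one-dimensional stratum which is not supersingular.
\end{abstract}

\section{Introduction}

Let $F$ be a non-archimedean local field, $\pi$ a uniformizer of $\cO_F$, and $\FF_q$ the residue field, of characteristic $p$. Put $k=\overline{\FF}_q$. To an integer $h\geq2$ and an open subgroup $K\subset{\rm GL}_h(\cO_F)$ is attached the \emph{Lubin--Tate space} $\cX_K$. This rigid space of dimension $h-1$ classifies deformations, with level $K$ structure, of the formal $\cO_F$-module of dimension $1$ and height $h$ over $k$. For $K=K_m:=1+\pi^m{\rm M}_h(\cO_F)$, it is denoted by $\cX(\pi^m)$. Its cohomology realizes the local Langlands and Jacquet--Langlands correspondences \cite{HT}. One would like to construct semistable models of these spaces, and to read both correspondences from the special fibers.

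Yoshida \cite{Yo} does this for $\cX(\pi)$ in every height, with a generalized semistable model, and finds Deligne--Lusztig varieties. For $h=2$ and $p\neq2$, Ito, Mieda and Tsushima \cite{IMT} compute components of the stable reduction of $\cX(\pi^2)$ together with their cohomology. See also \cite{IT}. In the same case, Weinstein \cite{We} treats all levels. Up to purely inseparable maps, his components are $\PP^1$ and the supersingular curves
\[
xy^q-x^qy=1,\qquad y^q+y=x^{q+1},\qquad y^q-y=x^2 .
\]
For $h\geq3$ and wildly ramified level, the work known to us constructs special affinoids whose reductions account for parts of the cohomology. See \cite{BW}, and \cite{On}, \cite{Ta} for recent results. These reductions are again of Deligne--Lusztig or Artin--Schreier type. So it is natural to hope that such varieties can be assembled into explicit semistable models in every height.

In this paper, we show that this problem is of a different nature in higher height. By a \emph{stratum} of a model, we mean a connected component of an intersection of irreducible components of the special fiber. For every $F$, with no restriction on $p$, we prove the following assertions. They are stated precisely in Theorem \ref{main}.

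\begin{itemize}
\item[(1)] Let $V$ be any variety over $k$. There are a height $h$ and a group $K_2\subset K\subset K_1$ such that every semistable model of $\cX_K$ has a stratum $S$ with $V$ birational to $S\times\PP^j$ for some $j$. In particular, every smooth projective curve of positive genus is forced to occur as a stratum.

\item[(2)] If the spaces $\cX_K$ with $K_2\subset K\subset K_1$ have semistable models for all $h$, then resolution of singularities holds over $k$ in all dimensions.

\item[(3)] If $h\geq3$, every semistable model of $\cX(\pi^2)$ has as a stratum the curve whose function field is the splitting field of $T^{q^h}+aT^q+T$ over $k(a)$. This curve has positive $p$-rank.
\end{itemize}

Assertions (1) and (2) hold for all regular models with normal crossings. They allow any finite extension of the base field, and any modification of the generic fiber. For this class of models, the converse of (2) holds if ${\rm char}\,F=p$. Resolution is meant in the weak sense of \ref{con}, which is, as far as we know, open in dimension at least $4$. For $h=2$, the curve in (3) is the supersingular Deligne--Lusztig curve which appears in \cite{IMT}. We stress that we do not construct semistable models. We determine strata which every such model must contain.

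The proofs rest on two properties of a model with normal crossings. The torsion points of the universal formal module give units on each open stratum, and a volume form gives a regular form there. Hence the poles of the reduction of a volume form must lie in smaller strata. We make this precise in Section \ref{pairs}. In Section \ref{univ}, we compute the polar locus for $K=1+\pi W+\pi^2{\rm M}_h(\cO_F)$, with $W$ a suitable group of nilpotent matrices. It is cut out by the determinant of a matrix of affine-linear forms, and this matrix is arbitrary. In Section \ref{prin}, we extend to all heights the computation in \cite{IMT} of the reduction of the too-supersingular locus of $\cX(\pi^2)$. The polar locus is then cut out by Dickson invariants.

Assertion (1) is a universality theorem in the spirit of Mn\"ev's theorem, as used by Lafforgue \cite{La} and Vakil \cite{Vak}. Our source of universality is instead Valiant's observation that every polynomial is a determinant \cite{Val}. The use of units to locate boundary divisors comes from tropical geometry, cf.\ \cite{Te}, and the use of volume forms is close to \cite{MN}. It is known from \cite{dJ} that quotients by finite groups are a central case of the resolution problem. The point of (2) is that the particular quotients in the second layer of the Lubin--Tate towers already contain all of it.

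\begin{notation}
Let $F_0$ be the completion of the maximal unramified extension of $F$. Let $F_2/F_0$ be the second Lubin--Tate extension, which has degree $q(q-1)$, and let $\pi_2$ be a uniformizer of it. We put $Q=q^h$. A variety over $k$ is assumed to be integral. A bar denotes the residue class of an element of a local ring. For a vector or a matrix $x$, we write $x^{(j)}$ for the result of raising each entry to the power $q^j$. For $x=(x_1,\dots,x_n)$, we write $d^nx=dx_1\wedge\dots\wedge dx_n$. The symbol $\doteq$ means equality up to a factor in $k^\times$.
\end{notation}

\section{Preliminaries from \cite{GH}, \cite{Dr} and \cite{St}}

In this section, we recall what we need on the deformation rings, and define the models to be studied.

\subsection{The universal deformation}\label{gh}

We use the model of \cite[Sections 5 and 12]{GH}. Over $\cO_F[u_1,\dots,u_h]$, there is a formal $\cO_F$-module $\cF$ whose logarithm $f(T)=\sum_{j\geq0}b_jT^{q^j}$ is given by
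\begin{equation}\label{log}
b_0=1,\qquad \pi b_j=\sum_{0\leq i<j}b_iu_{j-i}^{q^i},
\end{equation}
where $u_j=0$ for $j>h$. It satisfies
\begin{equation}\label{cong}
[\pi](T)\equiv u_jT^{q^j}\pmod{(\pi,u_1,\dots,u_{j-1},T^{q^j+1})}.
\end{equation}
If $u_j$ is given the weight $q^j-1$, the coefficient of $S^iT^j$ in $S+_{\cF}T$ is homogeneous of weight $i+j-1$. From now on we set $u_h=1$. Then $\cF$ is the universal deformation in height $h$, over $A_0=\cO_{F_0}[[u_1,\dots,u_{h-1}]]$.

The recursion \eqref{log} says that $\pi f(T)=\pi T+\sum_jf(u_jT^{q^j})$. Hence we have
\begin{equation}\label{mult}
[\pi](T)=f^{-1}(\pi T)+_{\cF}u_1T^q+_{\cF}\dots+_{\cF}u_hT^{q^h}.
\end{equation}
In particular, $f^{-1}(\pi T)$ has coefficients in $A_0$.

\subsection{Deformation rings with level structure}

Let $A_m$ be the deformation ring with Drinfeld level $\pi^m$-structure. By \cite[Section 4]{Dr}, it is a regular local ring, finite and flat over $A_0$, and the Drinfeld basis is a regular system of parameters. After inverting $\pi$, it is \'etale and Galois over $A_0$ with group ${\rm GL}_h(\cO_F/\pi^m)$. For $K\supset K_m$ we put $A_K=A_m^{K}$. The space $\cX_K$ is the generic fiber of ${\rm Spf}\,A_K$.

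By \cite{St}, the ring $A_2$ contains $\cO_{F_2}$, on which ${\rm GL}_h(\cO_F/\pi^2)$ acts through the determinant. Moreover, $A_2\otimes_{\cO_{F_2}}\cO_L$ is a domain for every finite extension $L/F_2$.

Let $Y_1,\dots,Y_h\in A_2$ be the Drinfeld basis, and put $X_i=[\pi](Y_i)$. Let $e_1,\dots,e_h$ be the standard basis of $\FF_q^h$. For $v\in\FF_q^h$, let $X_v\in A_1$ be the corresponding $\pi$-torsion point, so that $X_{e_i}=X_i$. The series $[\pi](T)$ is the product of $\prod_v(T-X_v)$ and a unit. Therefore we have
\begin{equation}\label{prod}
\pi={\rm unit}\cdot\prod_{v\neq0}X_v,\qquad X_i={\rm unit}\cdot\prod_v(Y_i-X_v).
\end{equation}
We identify $K_1/K_2$ with the additive group ${\rm M}_h(\FF_q)$. An element $w$ of this group fixes $A_1$, and acts by
\begin{equation}\label{act}
w(Y_i)=Y_i+_{\cF}X_{we_i}.
\end{equation}

\begin{lemma}\label{init}
Let $\fm$ be the maximal ideal of $A_2$. For $v\neq0$, the initial form of $X_v$ in ${\rm gr}_{\fm}A_2=k[Y_1,\dots,Y_h]$ is $(\sum_iv_iY_i)^Q$.
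\end{lemma}
\begin{proof}
The ideal $I=(X_1,\dots,X_h)$ of $A_2$ contains the maximal ideal of $A_0$. By \eqref{cong}, we have $X_i\in Y_i^Q+\fm^{Q+1}+\fm I$. Nakayama's lemma gives $I\subset\fm^Q$, and so $X_i\equiv Y_i^Q$ modulo $\fm^{Q+1}$. The formal module operations are linear modulo $I^2$. The assertion follows.
\end{proof}

\subsection{Models of $\cX_K$}\label{models}

\begin{definition}
Let $L/F_0$ be a finite extension. An \emph{snc model} of $\cX_K$ over $L$ is a regular scheme $\cY$ with a proper birational morphism
\[
\cY\to\Spec(A_K\otimes_{\cO_{F_0}}\cO_L),
\]
such that the support of the special fiber $\{\pi=0\}$ is a divisor with simple normal crossings. It is \emph{semistable} if the special fiber is also reduced.
\end{definition}

We do not require the morphism to be an isomorphism over $L$. Suppose that $\cO_{F_2}\subset A_K$. Since $\cY$ is normal, each connected component of $\cY$ is proper and birational over $A_K\otimes_{\cO_{F_2}}\cO_{L'}$, where $L'$ is a composite of $L$ and $F_2$. In this situation we replace $\cY$ by one component and $L$ by $L'$. The ring $A_K\otimes_{\cO_{F_2}}\cO_L$ is a complete local domain of dimension $h$ with residue field $k$.

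\section{Units and differential forms on a normal crossing pair}\label{pairs}

In this section, we explain how units and differential forms produce strata.

\subsection{Blowing up strata}

A \emph{pair} $(Z,D)$ consists of a regular integral noetherian scheme $Z$ and a reduced divisor $D=\sum D_i$ with simple normal crossings. We put $Z^\circ=Z\setminus D$. The \emph{strata} are $Z$ and the connected components of the intersections of the $D_i$. An snc model is regarded as a pair by means of its special fiber. We consider two operations.
\begin{itemize}
\item[(a)] Blow up a stratum other than $Z$, and take the reduced inverse image of $D$.
\item[(b)] Replace $(Z,D)$ by $(D_i,\sum_{j\neq i}D_j\cap D_i)$.
\end{itemize}
Operation (a) does not change $Z^\circ$. A \emph{descendant} of $(Z,D)$ is a pair obtained by finitely many of these operations.

\begin{lemma}\label{desc}
Every descendant of $(Z,D)$ is birational over $Z$ to $S\times\PP^j$, for some stratum $S$ of $(Z,D)$ and some $j\geq0$.
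\end{lemma}
\begin{proof}
Operation (b) creates no new strata. After operation (a), each stratum is either the strict transform of an old stratum, or the projectivization of a vector bundle on an old stratum.
\end{proof}

The next lemma is well known, cf.\ \cite{Go}.

\begin{lemma}\label{comb}
Let $g_1,\dots,g_s$ be units on $Z^\circ$. After finitely many blow-ups of strata, each $g_i$ defines a morphism to $\PP^1$.
\end{lemma}
\begin{proof}
It suffices to treat one function $g$. Write ${\rm div}(g)=\sum a_iD_i$. Call $(i,j)$ bad, of weight $a_i-a_j$, if $a_i>0>a_j$ and $D_i$ meets $D_j$. We must remove all bad couples. Blow up the components of $D_i\cap D_j$ for a bad couple of maximal weight. This separates $D_i$ from $D_j$, and the new components have the coefficient $a_i+a_j$. Suppose that a new component forms a bad couple with $D_l$, say with $a_i+a_j>0>a_l$. Then $(i,l)$ was bad, and the new weight $a_i+a_j-a_l$ is smaller than $a_i-a_l$. The opposite case is symmetric. So the number of bad couples of maximal weight drops, and the process stops.
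\end{proof}

\begin{lemma}\label{extract}
Let $A$ be a complete noetherian local domain of dimension $n$ with residue field $k$. Let $(Z,D)$ be a pair which is proper and birational over $A$. Let $B$ be a discrete valuation ring of the fraction field which dominates $A$. Suppose that there are units $t,g_1,\dots,g_{n-1}$ on $Z^\circ$ which lie in $B$, such that $\bar t=0$ and $\bar g_1,\dots,\bar g_{n-1}$ are algebraically independent over $k$. Then, after blow-ups of strata, $B$ is the local ring of a component $E$ of $D$, and $E$ is smooth and proper over $k$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{comb} to the $g_i$. Let $E$ be the closure of the center of $B$ on $Z$. It lies over the closed point of $\Spec A$, so it is proper over $k$. It dominates $(\PP^1_k)^{n-1}$, and $\dim Z\leq n$. Hence $E$ has codimension one, and its local ring is $B$. Since $t$ vanishes on $E$, we have $E\subset D$.
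\end{proof}

\subsection{Iterated residues}

\begin{lemma}\label{res}
Let $V\subset T\subset\Aff^N_k$ be closed subvarieties, with $T$ smooth at the generic point $\xi$ of $V$. Let $f_1,\dots,f_c$ be a regular system of parameters of $\cO_{T,\xi}$, and let $\theta$ be a generator of $\Omega^{\dim T}_{T,\xi}$. Let $(E,D)$ be a pair, proper over $k$, with function field $k(T)$. Assume the following.
\begin{itemize}
\item[(i)] Each coordinate function of $\Aff^N$ is zero or a unit on $E^\circ$.
\item[(ii)] The form $\theta/(f_1\cdots f_c)$ is regular on $E^\circ$.
\end{itemize}
Then $(E,D)$ has a descendant with function field $k(V)$ which again satisfies (i).
\end{lemma}
\begin{proof}
We use induction on $c$. There is nothing to prove if $c=0$. Otherwise, let $T_1\subset T$ be the component of $\{f_1=0\}$ through $\xi$. By Lemma \ref{comb}, we may assume that the coordinates define a morphism $E\to(\PP^1)^N$. It is proper and birational onto the closure of $T$. The local ring of $T$ at $T_1$ is a discrete valuation ring, so $T_1$ has a strict transform $E_1\subset E$ with function field $k(T_1)$.

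The form in (ii) has a simple pole along $E_1$. Hence $E_1$ is a component of $D$. Near a point of $E_1^\circ$ the form has no other pole, so its Poincar\'e residue is regular on $E_1^\circ$. This residue is $\theta_1/(f_2\cdots f_c)$, where $\theta_1$ generates $\Omega^{\dim T_1}_{T_1,\xi}$. A coordinate function which does not vanish on $T_1$ has its divisor on $E$ supported in the other components of $D$. So it is a unit on $E_1^\circ$. Thus the hypotheses hold for $V\subset T_1$ and $E_1$.
\end{proof}

\section{Computation of strata in the models of $\cX_K$}\label{univ}

In this section, we fix a closed subvariety $V\subset\Aff^d_k$ of codimension $c$. We construct a level $K$, and find $V$ in every snc model of $\cX_K$. The result is Proposition \ref{univprop}.

\subsection{Definition of the group $K$}\label{defK}

The following lemma is due to Valiant \cite{Val}.

\begin{lemma}\label{valiant}
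Every $\Delta\in\FF_q[s_1,\dots,s_d]$ is the determinant of a square matrix whose entries are polynomials over $\FF_q$ of degree at most one.
\end{lemma}
\begin{proof}
Consider the polynomials $\alpha(1-N)^{-1}\beta$, where $\alpha$ is a constant row, $\beta$ is a constant column, and $N$ is strictly upper triangular with entries of degree at most one. A scalar multiple of a monomial has this form, with its variables placed just above the diagonal. By taking block diagonal matrices, we see that every polynomial has this form. Finally,
\[
\alpha(1-N)^{-1}\beta=\det\begin{pmatrix}1-N&\beta\\-\alpha&0\end{pmatrix}.\qedhere
\]
\end{proof}

Choose $f_1,\dots,f_c\in k[s_1,\dots,s_d]$ which form a regular system of parameters of $\Aff^d$ at the generic point of $V$. Let $\Delta\in\FF_q[s_1,\dots,s_d]$ be the product of the Galois conjugates of $f_1\cdots f_c$. By Lemma \ref{valiant}, we can write
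\[
\Delta=\det(M_{ij}(s))_{1\leq i,j\leq r},\qquad
M_{ij}(s)=\sum_{l=1}^dm_{ijl}s_l+m_{i,j,d+1},
\]
with $m_{ijl}\in\FF_q$. We set
\[
n=r+d+1,\qquad h=n+1.
\]
For $1\leq j\leq r$, we define $w_j\in{\rm M}_h(\FF_q)$ by
\begin{equation}\label{defw}
w_je_i=\sum_{l=1}^{d+1}m_{ijl}e_{r+l}\quad(i\leq r),\qquad w_je_i=0\quad(i>r).
\end{equation}
Let $W$ be the $\FF_p$-span of $w_1,\dots,w_r$. It has order $p^r$, because $\Delta\neq0$. Let $K\subset K_1$ be the inverse image of $W$. The elements of $W$ have trace zero, so $\cO_{F_2}\subset A_K$.

For the rest of this section, $\cY$ is an snc model of $\cX_K$. As in \ref{models}, we assume that it is proper and birational over $A_K\otimes_{\cO_{F_2}}\cO_L$.

\subsection{The Igusa component}\label{igusa}

The group $W$ fixes $Y_i$ for $i>r$. Hence it acts on
\[
R:=A_2/(Y_h)=k[[y_1,\dots,y_n]],
\]
where $y_i$ is the image of $Y_i$. We write $x_i$ for the image of $X_i$. We put
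\[
b=\prod_{v\notin\FF_qe_h}X_v(Y_h-X_v)\in A_K .
\]
By \eqref{prod}, this element divides a power of $\pi$. By Lemma \ref{init}, its image in $R$ is not zero.

For $v\in\FF_q^\times e_h$, the elements $X_v/X_h$ and $(Y_h-X_v)/Y_h$ are units. So \eqref{prod} shows that $\pi/Y_h^{q(q-1)}$ is a unit of $A_2[1/b]$. This ring is normal. Hence $\pi_2/Y_h$ is also a unit, and
\[
A_2[1/b]/(\pi_2)=R[1/b].
\]
For $w\in W\setminus\{0\}$, there is an $i$ with $we_i\notin\FF_qe_h$. Then $w(Y_i)-Y_i$ is invertible in $A_2[1/b]$ by \eqref{act}. Thus $W$ acts freely on $\Spec A_2[1/b]$. Consequently, the special fiber of $A_K[1/b]\otimes_{\cO_{F_2}}\cO_L$ is the regular integral scheme
\[
U:=\Spec R^W[1/b],
\]
and $\Spec R[1/b]\to U$ is an \'etale $W$-covering.

In particular, the local ring of $A_K\otimes_{\cO_{F_2}}\cO_L$ at the generic point of $U$ is a discrete valuation ring. So the special fiber of $\cY$ has a component $Z$ birational to $U$. We regard $Z$ as a descendant of $\cY$. Since $Z$ is normal, it is proper and birational over the complete local domain $R^W$, which has dimension $n$.

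The divisor of $b$ on $\cY$ is supported in the special fiber, and does not contain $Z$. Therefore
\begin{equation}\label{toU}
Z^\circ\text{ maps into }U .
\end{equation}
The $W$-invariant elements $x_1,\dots,x_n$ and $y_{r+1},\dots,y_n$ divide $b$. Hence they are units on $U$, and so on $Z^\circ$.

\subsection{Computation of the reduction of a volume form}\label{vol}

We change variables as follows:
\[
t=y_n,\qquad z_i=y_i/t\quad(1\leq i\leq r),\qquad s_l=y_{r+l}/t\quad(1\leq l\leq d).
\]
Let $B$ be the valuation ring of the order of vanishing at the closed point of $\Spec R$. It is a localization of $R[z,s]$, with uniformizer $t$ and residue field $\kappa=k(\bar z,\bar s)$. The ring $B_0=B^W$ is a discrete valuation ring. It has the uniformizer $t$, and $B$ is free of rank $p^r$ over it. So its residue field $\kappa_0$ satisfies $[\kappa:\kappa_0]=p^r$.

We put $\epsilon=t^{Q-1}$. By \eqref{act}, \eqref{defw} and Lemma \ref{init}, we have
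\begin{equation}\label{move}
w_j(z_i)\equiv z_i+\epsilon M_{ij}(s)^Q\pmod{t\epsilon}.
\end{equation}
The group $W$ fixes $t$ and $s$, and it fixes the elements of $R$ modulo $t\epsilon$. Hence, for $w\in W$, the map $g\mapsto\overline{(w(g)-g)/\epsilon}$ on $B$ induces a derivation of $\kappa$ over $k(\bar s)$. This derivation depends additively on $w$. For $w=w_j$ it is $\sum_iP_{ij}\,\partial/\partial\bar z_i$, where
\[
P=(M_{ij}(\bar s)^Q),\qquad \det P=\Delta(\bar s)^Q\neq0 .
\]
These derivations kill $\kappa_0$. By comparing degrees, we obtain
\begin{equation}\label{kappa0}
\kappa_0=k(\bar z_1^p,\dots,\bar z_r^p,\bar s_1,\dots,\bar s_d).
\end{equation}

Put $J=\{0,\dots,p-1\}^r$. The monomials $z^\alpha$ with $\alpha\in J$ form a basis of $B$ over $B_0$. By \eqref{kappa0}, the point $z$ is therefore a zero of polynomials
\begin{equation}\label{Phi}
\Phi_i(T)=T_i^p-\zeta_i-\sum_{\alpha\in J\setminus\{0\}}c_{i\alpha}T^\alpha\qquad(1\leq i\leq r),
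\end{equation}
with $\zeta_i\in B_0$, $\bar\zeta_i=\bar z_i^p$ and $c_{i\alpha}\in tB_0$.

\begin{lemma}\label{jac}
The element $\epsilon^{-r(p-1)}\det\bigl((\partial\Phi_i/\partial T_j)(z)\bigr)$ lies in $B$. Its residue class is $\pm\Delta(\bar s)^{Q(p-1)}$.
\end{lemma}
\begin{proof}
We are in characteristic $p$, so we can write
\[
\Psi_i(S):=\epsilon^{-p}\Phi_i(z+\epsilon S)=S_i^p-\sum_{\alpha\in J}c'_{i\alpha}S^\alpha,
\]
with $c'_{i\alpha}$ in the fraction field of $B$. The coefficients of $\Phi_i$ are $W$-invariant. Hence $\Psi_i$ vanishes at the $p^r$ points $S_w=(w(z)-z)/\epsilon\in B^r$. By \eqref{move}, their reductions form the set $P\FF_p^r\subset\kappa^r$.

Put $N=(P_{ij}^p)P^{-1}$. The polynomials $S_i^p-\sum_jN_{ij}S_j$ vanish on $P\FF_p^r$. By using them to lower degrees, we see that the $S^\alpha$ with $\alpha\in J$ span the functions on this set. Thus the square matrix $(S_w^\alpha)_{w\in W,\alpha\in J}$ is invertible over $B$. It follows that the $c'_{i\alpha}$ lie in $B$, and that $\Psi_i$ reduces to $S_i^p-\sum_jN_{ij}S_j$. Now we have
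\[
\frac{\partial\Phi_i}{\partial T_j}(z)=\epsilon^{p-1}\frac{\partial\Psi_i}{\partial S_j}(0),
\]
and $\det N=(\det P)^{p-1}$. This proves the assertion.
\end{proof}

The rings $R$, $B$, $B_0$ and the local rings of $Z$ are regular, and are finite over their subrings of $p$-th powers. Their modules of K\"ahler differentials over $k$ are free of rank $n$. By \eqref{kappa0}, a basis for $B_0$ is given by $dt$, the $d\zeta_i$ and the $ds_l$.

We differentiate the equations $\Phi_i(z)=0$. Modulo $dt$ and the $ds_l$, each $dc_{i\alpha}$ lies in $\sum_jtB_0\,d\zeta_j$. Hence we obtain
\[
\det\Bigl(\frac{\partial\Phi_i}{\partial T_j}(z)\Bigr)\,d^rz\wedge d^ds\wedge dt\ \in\ (1+tB)\,d^r\zeta\wedge d^ds\wedge dt .
\]
We also have $d^ny=t^{n-1}d^rz\wedge d^ds\wedge dt$. By Lemma \ref{jac}, there are an integer $\nu$ and a unit $g\in B^\times$ such that
\begin{equation}\label{form}
t^{\nu}d^ny=g\,d^r\zeta\wedge d^ds\wedge\frac{dt}{t},\qquad \bar g=\pm\Delta(\bar s)^{-Q(p-1)} .
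\end{equation}

\subsection{Analysis of the polar locus}

By \ref{igusa}, the functions $t$, $s_l$ and $x_i/t^Q$ for $i\leq r$ are units on $Z^\circ$. The residue classes of the last $n-1$ of them are $\bar s_l$ and $\bar z_i^Q$, which are algebraically independent. We apply Lemma \ref{extract} to $B_0$. After blow-ups of strata of $Z$, we obtain a boundary component $E$, smooth and proper over $k$, with function field $\kappa_0=k(\bar\zeta,\bar s)$. The functions $\bar s_l$ and $\bar z_i^Q=\bar\zeta_i^{Q/p}$ are units on $E^\circ$. Hence so are the $\bar\zeta_i$.

We consider
\[
\omega=\bigotimes_{w\in W}w^*(t^\nu d^ny).
\]
This is a $W$-invariant regular section of $(\Omega^n)^{\otimes p^r}$ on $\Spec R[1/b]$. It descends to $U$, and it is regular on $Z^\circ$ by \eqref{toU}. By \eqref{form}, it has a pole of order $p^r$ along $E$. Near a point of $E^\circ$ it has no other pole, so its residue is regular on $E^\circ$. Since $W$ acts trivially on $\kappa$, this residue is the $p^r$-th tensor power of
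\begin{equation}\label{polar}
\pm\frac{d^r\bar\zeta\wedge d^d\bar s}{\Delta(\bar s)^{Q(p-1)}} .
\end{equation}
Thus the form \eqref{polar} is regular on $E^\circ$. Polynomials in $\bar s$ and the $\bar\zeta_i^{-1}$ are regular on $E^\circ$, and $f_1\cdots f_c$ divides $\Delta$. Therefore
\[
\frac{d^r\bar\zeta\wedge d^d\bar s}{\bar\zeta_1\cdots\bar\zeta_r\,f_1(\bar s)\cdots f_c(\bar s)}
\]
is regular on $E^\circ$. We can now apply Lemma \ref{res} to $\{0\}\times V\subset\Aff^r\times\Aff^d$. This gives the following proposition.

\begin{proposition}\label{univprop}
Let $V\subset\Aff^d_k$ be a closed subvariety, and let $h$ and $K$ be as in \ref{defK}. Every snc model of $\cX_K$, over every finite extension of $F_0$, has a descendant $V'$ with the following properties. It is smooth and proper over $k$, its function field is $k(V)$, and each coordinate $s_l$ is zero or a unit on $V'^\circ$.
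\end{proposition}

\section{Computation of strata in the models of $\cX(\pi^2)$}\label{prin}

In this section, we treat the principal level, and we assume that $h\geq3$. We choose $\varpi$ with $\varpi^{q^{h+1}(Q-1)}=\pi$. Every fractional power of $\pi$ below is understood as a power of $\varpi$. Until \ref{prank}, we assume that $L\supset F_2(\varpi)$. We put
\[
\lambda=\pi^{1/(Q-1)},\qquad \gamma=\pi^{(q-1)/q^{h+1}},\qquad g_i=\pi^{1-q^{-i}}\quad(0\leq i\leq h).
\]
Note that $g_{i+1}=g_i\gamma^{q^{h-i}}$, and that $\pi$ divides $g_1^2$ and $p$.

For a column vector $x$ of length $h$ and $0\leq i\leq h-1$, we put
\begin{align*}
D_i(x)&=\det\bigl(x^{(0)},\dots,\widehat{x^{(h-i)}},\dots,x^{(h)}\bigr),\\
H_i(x)&=\det\bigl(x,x^{(i+1)},\dots,x^{(i+h-1)}\bigr),\\
\theta_i(x)&=\det\bigl(dx,x^{(i+1)},\dots,x^{(i+h-1)}\bigr).
\end{align*}
The $D_i$ are non-zero homogeneous polynomials modulo $p$, and $dH_i\equiv\theta_i$ modulo $p$. The polynomial $\delta:=D_0=H_0$ is the Moore determinant. Modulo $p$, it is a product of distinct linear forms, one for each $\FF_q$-rational hyperplane.

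\subsection{The Deligne--Lusztig variety}\label{DL}

Suppose that the relation
\begin{equation}\label{rel}
x+a_1x^{(1)}+\dots+a_{h-1}x^{(h-1)}+x^{(h)}=0
\end{equation}
holds in a ring of characteristic $p$, and that $\delta(x)$ is a unit. By substituting for $x^{(h)}$ in the determinants, we find
\begin{equation}\label{cramer}
\delta(x)^{q-1}=(-1)^h,\qquad D_i(x)=(-1)^ia_{h-i}\,\delta(x)\quad(1\leq i\leq h-1).
\end{equation}
Conversely, a vector $x$ with $\delta(x)^{q-1}=(-1)^h$ satisfies a unique relation \eqref{rel}. So the scheme $\{\delta^{q-1}=(-1)^h\}$ over $k$ is the ${\rm GL}_h(\FF_q)$-torsor over $\Aff^{h-1}$ of bases of the roots of $T+\sum a_jT^{q^j}+T^Q$.

We write ${\rm DL}$ for any of the $q-1$ isomorphic hypersurfaces $\{\delta=c\}$ with $c^{q-1}=(-1)^h$. It is irreducible, by Eisenstein's criterion at a linear factor of $\delta$ applied to the homogenized equation. It is \'etale over $\Aff^{h-1}$ by the map $(D_1,\dots,D_{h-1})$.

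The linear form $\theta_i$ kills $x^{(j)}$ for $i<j\leq h-1$, and takes the value $\delta^{q^i}$ on $x^{(i)}$. Since $\theta_0=d\delta$, the forms $\theta_1,\dots,\theta_{h-1}$ are a basis of $\Omega^1_{\rm DL}$.

\subsection{Computation of the reduction of the too-supersingular locus}

Let $\mathbf v$ be the $\fm$-adic order on $A_2$, normalized by $\mathbf v(\pi)=1$. We extend it to the fraction field of $A_2\otimes_{\cO_{F_2}}\cO_L$. Let $B$ be the valuation ring, and $\kappa$ its residue field. By Lemma \ref{init} and \eqref{prod}, we can change variables as follows:
\[
X_i=\lambda x_i,\qquad Y_i=\lambda^{1/Q}y_i,\qquad x_i,y_i\in B^\times .
\]
The ratios $\bar y_i/\bar y_1$ for $i\geq2$ are algebraically independent over $k$. The $\bar x_i$ are linearly independent over $\FF_q$, so $\delta(x)$ is a unit.

The coefficient of $T^{q^j}$ in $[\pi](T)={\rm unit}\cdot\prod_v(T-X_v)$ lies in $\lambda^{Q-q^j}B$. By \eqref{cong} and induction on $j$, the same holds for $u_j$. So we can write
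\begin{equation}\label{aj}
u_j\lambda^{q^j-1}=\pi a_j,\qquad a_j\in B,\quad a_h=1 .
\end{equation}

\begin{lemma}\label{approx}
The relation \eqref{rel} holds in $B/\pi B$. Moreover, we have
\[
x\equiv y^{(h)}+\sum_{i=1}^{h-1}g_ia_{h-i}\,y^{(h-i)}\pmod{g_h}.
\]
\end{lemma}
\begin{proof}
We compute in the completion $\hat B$. By \eqref{aj} and the homogeneity of $\cF$, we have $S+_{\cF}T\equiv S+T$ modulo $\pi\rho$, whenever $\rho\in\lambda\hat B$ and $S,T\in\rho\hat B$. By \eqref{log}, \eqref{aj} and induction, we have $b_j\lambda^{q^j-1}\in B$. Hence $f(\lambda T)/\lambda$ and its inverse lie in $T+T^2B[[T]]$. This gives
\[
f^{-1}(\pi X_l)\equiv\pi\lambda x_l\pmod{\pi^2\lambda},\qquad f^{-1}(\pi Y_l)\in\lambda g_h\hat B .
\]
Furthermore, we have $u_jX_l^{q^j}=\pi\lambda a_jx_l^{q^j}$ and $u_jY_l^{q^j}=\lambda g_{h-j}a_jy_l^{q^j}$. We substitute these into \eqref{mult}, and use $[\pi](X_l)=0$ and $[\pi](Y_l)=X_l$. The two assertions follow.
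\end{proof}

By \eqref{cramer}, we have $\delta(x)\equiv c$ modulo $\pi$, for a Teichm\"uller representative $c\in\cO_{F_0}^\times$. By Lemma \ref{approx}, we have $x^{(j)}\equiv y^{(h+j)}$ modulo $\pi$ for $j\geq1$. We expand $\delta(x)$ by linearity in its first column, and obtain
\[
c\equiv H_0(y)^{q^h}+\sum_{i=1}^{h-1}g_ia_{h-i}H_i(y)^{q^{h-i}}\pmod{g_h}.
\]
Again by \eqref{cramer}, we have $a_{h-i}\equiv(-1)^ic^{-1}D_i(y)^{q^h}$ modulo $g_1$. We choose Teichm\"uller representatives $c_i$ with $c_0^{q^h}=c$ and $\bar c_i^{\,q^{h-i}}=(-1)^i\bar c^{-1}$ for $i\geq1$. We set
\[
\psi_0=H_0(y)-c_0,\qquad \psi_i=c_iD_i(y)^{q^i}H_i(y)\quad(1\leq i\leq h-1).
\]
Then the congruence becomes
\begin{equation}\label{witt}
\sum_{i=0}^{h-1}g_i\psi_i^{q^{h-i}}\equiv0\pmod{g_h}.
\end{equation}

We extract roots from \eqref{witt} one at a time, as in \cite{Ep}, and as in \cite{IMT} for $h=2$. We define
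\begin{equation}\label{defZ}
Z_0=0,\qquad \gamma Z_{i+1}=Z_i^q+\psi_i\quad(0\leq i\leq h-1).
\end{equation}
We claim that, for $0\leq i\leq h$, we have $Z_i\in B$ and
\[
g_iZ_i^{q^{h-i+1}}+\sum_{j=i}^{h-1}g_j\psi_j^{q^{h-j}}\equiv0\pmod{g_h}.
\]
For $i=0$ this is \eqref{witt}. Assume it for some $i<h$. The sum of the first two terms is congruent modulo $p$ to
\[
g_i(Z_i^q+\psi_i)^{q^{h-i}}=g_{i+1}Z_{i+1}^{q^{h-i}} .
\]
All other terms lie in $g_{i+1}B$. Hence $Z_{i+1}\in B$, and the claim follows. By reducing \eqref{defZ}, we obtain the equations
\begin{equation}\label{eqs}
\delta(\bar y)=\bar c_0,\qquad \bar Z_i^q=-\bar\psi_i\quad(1\leq i\leq h-1).
\end{equation}

\begin{proposition}\label{field}
Put $\eta_i=\bar y_i^{1/q}$. Then $\eta$ is a generic point of ${\rm DL}$, and $\kappa=k(\eta)$. A uniformizer of $L$ is a uniformizer of $B$.
\end{proposition}
\begin{proof}
By \eqref{eqs}, the point $\bar y$ is a generic point of ${\rm DL}$, and hence so is $\eta$. We have $d\bar\psi_i\doteq D_i(\bar y)^{q^i}\theta_i(\bar y)$. By \ref{DL}, the $\bar\psi_i$ for $i\geq1$ thus form a separating transcendence basis of $k(\bar y)$. Hence \eqref{eqs} gives $\kappa\supset k(\bar y)^{1/q}=k(\eta)$.

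By \eqref{rel}, the point $\bar x=\eta^{(h+1)}$ is algebraic over $k(\bar a)$. So $\bar a_1,\dots,\bar a_{h-1}$ are algebraically independent. Therefore the valuation of a series in $\cO_L[[u_1,\dots,u_{h-1}]]$ is the minimum of the valuations of its terms. On the fraction field of this ring, $\mathbf v$ has the residue field $k(\bar a)$ and the value group $\mathbf v(L^\times)$. The fraction field of $B$ has degree
\[
|{\rm SL}_h(\cO_F/\pi^2)|=q^{h^2-1}|{\rm SL}_h(\FF_q)|
\]
over that field. On the other hand, $[k(\eta):k(\bar x)]=q^{(h+1)(h-1)}$, and ${\rm SL}_h(\FF_q)$ acts faithfully on $k(\bar x)$ over $k(\bar a)$. So the residue degree of $k(\eta)$ already exhausts the degree. The remaining assertions follow.
\end{proof}

\subsection{Analysis of the polar locus}\label{polar2}

Let $\cY$ be an snc model of $\cX(\pi^2)$ over $L$. The $y_i$ and $\pi$ are units on $\cY^\circ$, by \eqref{prod}. By Lemma \ref{extract}, after blow-ups of strata, $B$ is the local ring of a component $E$ of the special fiber, smooth and proper over $k$. The $\bar y_i$ are units on $E^\circ$. Hence so are the $\eta_i$.

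By Proposition \ref{field}, the component $E$ has multiplicity one. Therefore the formal completion $\mathfrak Y$ of $\cY$ along $E^\circ$ is a smooth formal scheme of finite type over $\cO_L$. The $y_i$ are regular functions on it. We compute in the locally free sheaf $\Omega^1_{\mathfrak Y/\cO_L}$. On a dense open subset, \eqref{defZ} gives
\[
\gamma\,dZ_1\equiv\theta_0(y),\qquad
\gamma\,dZ_{i+1}\equiv c_iD_i(y)^{q^i}\theta_i(y)\quad(i\geq1)\pmod p .
\]
Since $\mathbf v(\gamma)<1$, the global section $\theta_i(y)$ is divisible by $\gamma$ on this subset, and hence on all of $\mathfrak Y$. Let $\alpha_i$ be the reduction of $\gamma^{-1}\theta_i(y)$. It is a regular $1$-form on $E^\circ$.

By \eqref{eqs}, we have $\bar Z_i\doteq D_i(\eta)^{q^i}H_i(\eta)$ for $1\leq i\leq h-1$. Note also that $D_i(\bar y)=D_i(\eta)^q$, and that $D_0(\eta)$ is a constant. Hence we obtain
\[
\alpha_i\doteq\Bigl(\frac{D_{i+1}(\eta)}{D_i(\eta)}\Bigr)^{q^{i+1}}\theta_{i+1}(\eta)\qquad(0\leq i\leq h-2).
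\]
Omitting $\eta$ from the notation, we conclude that
\[
\alpha_0\wedge\dots\wedge\alpha_{h-2}\doteq
\frac{D_{h-1}^{q^{h-1}}\,\theta_1\wedge\dots\wedge\theta_{h-1}}{\prod_{i=1}^{h-2}D_i^{q^i(q-1)}}
\]
is regular on $E^\circ$. The $D_i$ are regular on $E^\circ$. So the form remains regular if we replace the denominator by $D_1\cdots D_{h-2}$.

Let $C_0\subset{\rm DL}$ be a component of the curve $D_1=\dots=D_{h-2}=0$, and let $C$ be its smooth compactification. By \ref{DL}, the function field of $C$ is the splitting field of
\begin{equation}\label{tri}
T^Q+aT^q+T
\end{equation}
over $k(a)$, where $a\doteq D_{h-1}$. At the generic point of $C_0$, the functions $D_1,\dots,D_{h-2}$ are a regular system of parameters, and the numerator above generates $\Omega^{h-1}_{\rm DL}$. By Lemma \ref{res}, the curve $C$ is a descendant of $\cY$.

\subsection{The $p$-rank of the curve $C$}\label{prank}

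Trinomials such as \eqref{tri} are studied by Abhyankar \cite{Ab}. We need only the following fact.

\begin{lemma}\label{positive}
For $h\geq3$, the curve $C$ has positive $p$-rank.
\end{lemma}
\begin{proof}
Let $\Lambda\simeq\FF_q^h$ be the space of roots of \eqref{tri}, and let $G\subset{\rm GL}(\Lambda)$ be the Galois group. The polynomial $T^{Q-1}+aT^{q-1}+1$ is irreducible, being linear in $a$ with coprime coefficients. So $G$ is transitive on $\Lambda\setminus\{0\}$.

Let $P\in C$ be a point over $a=\infty$. By the Newton polygon, the roots which vanish at $P$ form a line $\ell_P\subset\Lambda$. All other roots have poles at $P$ of one and the same order. An element $\tau$ of the wild inertia group $I_P$ preserves the leading term of each root. Hence
\[
(\tau-1)\Lambda\subset\ell_P,\qquad(\tau-1)\ell_P=0 .
\]
Elements with these two properties have order dividing $p$, and commute with each other. The group $I_P$ is not trivial, because $\Aff^1$ has no non-trivial connected tame \'etale covering.

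Suppose that $C$ has $p$-rank zero. By the Deuring--Shafarevich formula, each automorphism of order $p$ then has exactly one fixed point. If $\ell_P=\ell_{P'}$, then $I_P$ commutes with $I_{P'}$, so it fixes $P'$, and $P=P'$. Thus $P\mapsto\ell_P$ is a $G$-equivariant bijection onto the set of lines of $\Lambda$. But a non-trivial element of $I_P$ fixes every line in a hyperplane. Since $h\geq3$, it fixes more than one point of $C$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prinprop}
Let $h\geq3$, and let $\cY$ be an snc model of $\cX(\pi^2)$ over a finite extension $L/F_0$. Assume that $L\supset F_2(\varpi)$, or that $\cY$ is semistable. Then $\cY$ has a stratum isomorphic to $C$.
\end{proposition}
\begin{proof}
Assume first that $L\supset F_2(\varpi)$. By \ref{polar2} and Lemma \ref{desc}, the curve $C$ is birational to $S\times\PP^j$ for a stratum $S$, which is smooth and proper over $k$. The genus of $C$ is positive by Lemma \ref{positive}. Hence $j=0$ and $S\simeq C$.

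Assume next that $\cY$ is semistable, and put $L'=LF_2(\varpi)$. Locally on $\cY\otimes\cO_{L'}$, the product of equations of the components of the special fiber is a power of a uniformizer of $L'$, up to a unit. So this scheme is log regular, and has the same strata in the special fiber as $\cY$. By \cite[(10.4)]{Ka}, a subdivision of its fan gives an snc model over $L'$. Each open stratum of the new special fiber is a torsor under a split torus over an open stratum of the old one. The new model has the stratum $C$, by the first case. Since $C$ is not rational, it is also a stratum of $\cY$.
\end{proof}

\section{Conclusion}

\subsection{The main theorem}\label{con}

We say that \emph{resolution holds over $k$} if the following is true. For every projective variety $V$ over $k$ and every non-zero coherent ideal $\mathcal I\subset\cO_V$, there is a proper birational morphism $V'\to V$ such that $V'$ is smooth, and $\mathcal I\cO_{V'}$ is the ideal of a divisor whose support has simple normal crossings. We do not ask the morphism to be an isomorphism over a prescribed open set.

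\begin{theorem}\label{main}
Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $k=\overline{\FF}_p$.
\begin{enumerate}
\item Let $V$ be a variety over $k$. There are a height $h$ and a group $K_2\subset K\subset K_1$ with the following property. Every snc model of $\cX_K$, over every finite extension of $F_0$, has a stratum $S$, proper over $k$, such that $V$ is birational to $S\times\PP^j$ for some $j\geq0$.

\item Consider the following statements.
\begin{itemize}
\item[(a)] For all $h$ and all $K$, the space $\cX_K$ has an snc model over $F_0$.
\item[(b)] For all $h$ and all $K_2\subset K\subset K_1$, the space $\cX_K$ has an snc model over some finite extension of $F_0$.
\item[(c)] Resolution holds over $k$.
\end{itemize}
Then {\rm (a)}$\Rightarrow${\rm (b)}$\Rightarrow${\rm (c)}. If ${\rm char}\,F=p$, the three statements are equivalent.

\item Let $h\geq3$. Every semistable model of $\cX(\pi^2)$, over every finite extension of $F_0$, has a stratum which is a smooth projective curve of positive $p$-rank. In particular, this stratum is not supersingular.
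\end{enumerate}
\end{theorem}

\begin{proof}
Assertion 1 follows from Proposition \ref{univprop}, applied to an affine open subset of $V$, and from Lemma \ref{desc}. Assertion 3 follows from Proposition \ref{prinprop} and Lemma \ref{positive}.

We prove assertion 2. Clearly (a) implies (b). Assume (b). Let $V\subset\PP^N$ and $\mathcal I$ be given. We may assume that no homogeneous coordinate $T_i$ vanishes identically on $V$. Choose forms $G_1,\dots,G_m$ of a common degree $e$ which generate $\mathcal I$, and which do not vanish identically on $V$. The functions $T_i/T_0$ and $G_j/T_0^e$ embed $V\setminus\{T_0=0\}$ in an affine space.

We apply Proposition \ref{univprop} to this embedding and to a model given by (b). We obtain a smooth proper pair $(V',D)$ with function field $k(V)$, such that all these functions are units on $V'^\circ$. By Lemma \ref{comb}, we may assume that all ratios $T_i/T_{i'}$ and $G_j/G_{j'}$ define morphisms to $\PP^1$. Then, at each point of $V'$, there is an $i$ such that all $T_{i'}/T_i$ are regular. So $V'\to V$ is a morphism. Similarly, $\mathcal I\cO_{V'}$ is generated at that point by a single function $G_j/T_i^e$, which is a unit on $V'^\circ$. This proves (c).

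Finally, assume (c) and $F=\FF_q((\pi))$. The universal deformation then has an additive model with
\[
[\pi](T)=\pi T+u_1T^q+\dots+u_{h-1}T^{q^{h-1}}+T^Q,
\]
as recalled in \cite[Section 2]{IMT}. This model is defined over $\tilde A_0=k[\pi,u_1,\dots,u_{h-1}]$. Let $K\supset K_m$. The $K$-orbits of bases of the $\pi^m$-torsion form a finite \'etale scheme over $\tilde A_0[1/\pi]$. Let $\tilde A_K$ be the normalization of $\tilde A_0$ in it. The homomorphism $\tilde A_0\to A_0$ is regular, so $\tilde A_K\otimes_{\tilde A_0}A_0$ is normal, and hence is equal to $A_K$. We apply (c) to a projective closure of each component of $\Spec\tilde A_K$, and to an extension of the ideal $(\pi)$. Regularity and simple normal crossings are preserved by the base change to $A_0$. So we obtain an snc model of $\cX_K$ over $F_0$.
\end{proof}

\subsection{Shimura varieties}

Let ${\rm char}\,F=0$. We consider a Shimura variety of dimension $h-1$ as in \cite{HT}, at a place with completion $F$, with sufficiently small level away from $p$. Let $\mathcal S/\cO_{F_0}$ be its smooth model of level ${\rm GL}_h(\cO_F)$. Let $S_K$ be the covering of level $K$ of its generic fiber. By a semistable model of $S_K$, we mean a strictly semistable model over some $\cO_L$, together with a proper morphism to $\mathcal S$ extending the covering.

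\begin{corollary}
Assertions 1 and 3 of Theorem \ref{main} hold for the semistable models of $S_K$ and $S_{K_2}$ respectively. Suppose that, for each $h$ and each $K_2\subset K\subset K_1$, some such $S_K$ has a semistable model. Then resolution holds over $k$.
\end{corollary}
\begin{proof}
By \cite[Chapter III]{HT}, the completed local ring of $\mathcal S$ at a supersingular point is $A_0$, and the covering $S_K$ pulls back to $\Spec A_K[1/\pi]$. The morphism $\Spec A_0\to\mathcal S$ is regular. So a semistable model of $S_K$ pulls back to a semistable model of $\cX_K$. The strata of the latter which lie over the closed point are strata of the former. We now apply Theorem \ref{main}.
\end{proof}

\begin{remark}
For $h=3$, snc models exist over every $L$, by \cite{CP} and \cite{CJS}. Proposition \ref{prinprop} shows that all such models of $\cX(\pi^2)$ contain the curve $C$ once $L\supset F_2(\varpi)$. For large $h$, we do not know whether the spaces in Theorem \ref{main}.1 have snc models. By Theorem \ref{main}.2, an affirmative answer would settle the resolution problem over $k$. Our universality result uses levels which are not principal, and we do not know whether the spaces $\cX(\pi^m)$ alone have the same property.
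\end{remark}

\end{document}
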